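\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\eee}{\mathrm{e}}
\newcommand{\Ex}{\mathrm{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Cor}{\mathrm{Cor}}
\newcommand{\Trel}{T_{\rm relax}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\title{Phase Transition for Glauber Dynamics for Independent Sets on Sparse Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the relaxation time of the Glauber dynamics for the hard-core model on graphs that are sparse but otherwise arbitrary. On regular trees, the worst boundary condition slows the dynamics near the reconstruction threshold. On the worst graphs of a given maximum degree, the dynamics slows at the much smaller uniqueness threshold. We determine the threshold of each individual graph of bounded degree and large girth. The relaxation time is $O(n)$ for all vertex activities up to $\lambda$ if and only if the Bethe free energy is uniformly convex on the corresponding region. This is a condition on an explicit sparse matrix, and it does not refer to the Gibbs distribution.

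We also locate the phase transition for graphs of unbounded degree in which every subgraph has average degree at most $d$. On all such graphs the relaxation time is at most $10n$ when $\lambda\le 1/(6d)$. For girth at least $6$ and large $d$ there is a sharp transition at $\lambda\sim\kappa/d$, where $\kappa=(\sqrt2-1)\eee^{\sqrt2}=1.7037\ldots$. Below this point the relaxation time is $O(n)$. Above it the relaxation time can be exponential, and there is no FPRAS for the partition function unless $NP=RP$. In particular, the threshold for average degree $d$ is strictly smaller than the threshold $\eee/d$ for maximum degree $d$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Statistical physics predicts that local Markov chains on locally tree-like graphs are governed by calculations on trees. Several different thresholds can be computed on a tree, and which of them matters depends on the graph. This paper settles the question for the hard-core model under worst-case external fields.

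Let $G=(V,E)$ have $n$ vertices, and give each vertex an activity $a_v\ge0$. The Gibbs distribution $\mu$ assigns to an independent set $\sigma$ the probability $Z^{-1}\prod_{v\in\sigma}a_v$, where $Z$ is the partition function. The usual model has $a_v=\lambda$ for all $v$. A boundary condition fixes some spins, which amounts to setting some activities to zero. We therefore consider all activity vectors $a\in[0,\lambda]^V$. One step of the Glauber dynamics is as follows:
\begin{itemize}
\item Pick $v\in V$ uniformly at random and remove it from the current set.
\item If no neighbor of $v$ is occupied, add $v$ with probability $a_v/(1+a_v)$.
\end{itemize}
The relaxation time $\Trel$ is the inverse of the spectral gap. The best possible order is $n$.

Over all graphs of maximum degree $\Delta$, the transition is at the uniqueness threshold $\lambda_c(\Delta)=(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta\sim\eee/\Delta$. Below it there is an approximation scheme for $Z$ \cite{Weitz} and the dynamics mixes rapidly \cite{ALO,CLV}. Above it, approximating $Z$ is NP-hard \cite{Sly,SS,GSV}.

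Particular graphs can behave very differently. Restrepo, \v{S}tefankovi\v{c}, Vera, Vigoda and Yang \cite{RSVVY} showed that on the complete $b$-ary tree the relaxation time is $n^{1+o_b(1)}$ under every boundary condition essentially up to the reconstruction threshold, which is polylogarithmic in $b$. Beyond it they constructed a boundary condition that causes a polynomial slow-down. Chen et al.\ \cite{CCCYZ} gave a sufficient condition in terms of the least adjacency eigenvalue, and it reaches $\lambda=\Theta(\Delta^{-1/2})$ on random regular graphs. Trees, random regular graphs and random regular bipartite graphs have the same local structure away from the leaves, so no criterion based on that structure alone can explain all three.

Our criterion is the convexity of the Bethe free energy. For $\omega\in[0,\infty)^V$ with $\omega_u\omega_v<1$ on every edge, put $\rho_{uv}=\sqrt{\omega_u\omega_v}$. Define numbers $\Lambda_v(\omega)$ and a symmetric matrix $H(\omega)$ by
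\begin{align*}
\Lambda_v(\omega)&=\omega_v\prod_{u\sim v}\frac{1+\omega_u}{1-\rho_{uv}^2},\\
x^{\mathsf T}H(\omega)x&=\sum_{v\in V} x_v^2+\sum_{uv\in E}\frac{\rho_{uv}^2(x_u^2+x_v^2)+2\rho_{uv}x_ux_v}{1-\rho_{uv}^2}.
\end{align*}
The equations $\Lambda_v(\omega)=a_v$ say that the marginals $\omega_v/(1+\omega_v)$ are a fixed point of belief propagation. The matrix $H(\omega)$ is the normalized Hessian of the Bethe free energy at that point (see \cite{WF}). Let
\[
\cB(\lambda)=\{\omega:\Lambda_v(\omega)\le\lambda\text{ for all }v\},
\qquad
\beta(G,\lambda)=\min_{\omega\in\cB(\lambda)}\lambda_{\min}(H(\omega)).
\]

\begin{theorem}
\label{thm:bethe}
For all $\Delta$, $\lambda>0$ and $\delta\in(0,1]$ there are $g$ and $C$ such that the following hold for every graph $G$ of maximum degree at most $\Delta$ and girth at least $g$.
\begin{enumerate}
\item\label{bethe:fast} {\bf If $\beta(G,\lambda)\ge\delta$:} for every $a\in[0,\lambda]^V$,
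\[\Trel\le Cn.\]
With all activities equal to $\lambda$, the mixing time is $O(n\log n)$ under every boundary condition.
\item\label{bethe:slow} {\bf If $\beta(G,\lambda)<\delta/2$:} for some $a\in[0,\lambda]^V$,
\[\Trel>n/\delta.\]
\end{enumerate}
\end{theorem}

Thus, along any sequence of bounded-degree graphs $G_k$ with girth tending to infinity, the worst-case relaxation time is $O(n)$ if and only if $\liminf_k\beta(G_k,\lambda)>0$. For example, on a $\Delta$-regular bipartite graph take $\omega\equiv1/(\Delta-1)$. Then $\Lambda_v=\lambda_c(\Delta)$, and the vector that is $\pm1$ on the two sides is a null vector of $H$. On trees, the theorem shows that the slow-down of \cite{RSVVY} is also a degeneration of $H$. Earlier results for large girth, such as \cite{EHSVY,CLMM}, assume decay of correlations on the tree from the worst boundary condition, and so they stop at uniqueness.

Our second result needs no bound on the degrees. Let $\cG_d$ be the class of graphs in which every subgraph has average degree at most $d$. Forests lie in $\cG_2$, planar graphs lie in $\cG_6$, and graphs of degeneracy or arboricity $k$ lie in $\cG_{2k}$.

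\begin{theorem}
\label{thm:sparse}
Let $\kappa=(\sqrt2-1)\eee^{\sqrt2}$.
\begin{enumerate}
\item\label{sparse:all} {\bf For all $d\ge1$ and $\lambda\le1/(6d)$:} every $G\in\cG_d$ and $a\in[0,\lambda]^V$ satisfy
\[\Trel\le10n.\]
\item\label{sparse:below} {\bf For all $c<\kappa$, $d\ge d_0(c)$ and $\lambda\le c/d$:} every $G\in\cG_d$ of girth at least $6$ and every $a\in[0,\lambda]^V$ satisfy
\[\Trel\le\frac{5n}{1-c/\kappa}.\]
\item\label{sparse:above} {\bf For all $c>\kappa$, $d\ge d_0(c)$ and $\lambda=c/d$:} there is a $\Delta$ for which the following hold on the graphs in $\cG_d$ of girth at least $6$ and maximum degree at most $\Delta$, with all activities equal to $\lambda$.
\begin{enumerate}
\item There is a sequence of such graphs with $\Trel=\eee^{\Omega(n)}$.
\item There is no FPRAS for $Z$ unless $NP=RP$.
\end{enumerate}
\end{enumerate}
\end{theorem}

\begin{remark*}
In Parts \ref{sparse:all} and \ref{sparse:below}, the reduction from counting to sampling \cite{JVV} gives an FPRAS for $Z$. Hence $\kappa/d$ is the computational threshold for graphs of girth at least $6$, to first order in $d$. Without the girth assumption we determine the threshold only between $1/(6d)$ and $(\kappa+o(1))/d$. We do not know whether $\kappa$ is the right constant there.
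\end{remark*}

The maximum degree has previously been replaced by the spectral radius \cite{Hayes}, the connective constant \cite{SSSY} and the least eigenvalue \cite{CCCYZ}. All three are unbounded already on $\cG_2$. Optimal relaxation at constant activity was known for arbitrary trees \cite{EHSV,CYYZ}. For planar graphs, large activities are hard \cite{GJM}, and small activities were treated recently by Guo and Zhang (see the references in \cite{LO}). To our knowledge, no bound independent of the degrees was known for all of $\cG_d$.

Section \ref{sec:background} collects the tools we use. Section \ref{sec:approach} explains the constant $\kappa$ and proves the two lemmas that determine it. Theorem \ref{thm:bethe} is proved in Section \ref{sec:bethe}. The lower bounds of Theorem \ref{thm:sparse} are proved in Section \ref{sec:lower}, and the upper bounds in Section \ref{sec:upper}.

\section{Background}
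\label{sec:background}

Vertices of activity zero are regarded as deleted. Write $N(v)$ and $N[v]$ for the open and closed neighborhoods of $v$, and $\sigma_v$ for the indicator of $v\in\sigma$. Call $v$ \emph{free} if $\sigma\cap N[v]=\emptyset$, and let $\chi_v$ be the indicator of this event. For free $v$ we have $\mu(\sigma+v)=a_v\mu(\sigma)$, and we put $\nabla_vf(\sigma)=f(\sigma+v)-f(\sigma)$. Define
\[
\cE(f)=\sum_v a_v\Ex\big[\chi_v(\nabla_vf)^2\big]=\Ex\sum_{v\in\sigma}\big(f(\sigma)-f(\sigma-v)\big)^2 ,
\]
and let $\gamma(a)$ be the largest $\gamma$ such that $\gamma\Var f\le\cE(f)$ for all $f$.

Let $P_v$ be conditional expectation given all spins except $\sigma_v$. The transition matrix is $n^{-1}\sum_vP_v$, and $\langle f,(I-P_v)f\rangle=\frac{a_v}{1+a_v}\Ex[\chi_v(\nabla_vf)^2]$. Therefore
\begin{equation}
\label{eq:gap}
n/\gamma(a)\le\Trel\le(1+\lambda)n/\gamma(a).
\end{equation}
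Let $\Cor$ be the correlation matrix of the spins with $a_v>0$. Testing the gap on linear functions gives
\begin{equation}
\label{eq:cor}
\|\Cor\|\le\Trel/n .
\end{equation}
Testing it on an indicator gives $\Trel\ge1/\Phi_S$, where $\Phi_S$ is the stationary flow out of $S$ divided by $\mu(S)\mu(\bar S)$.

We use three published results.

\begin{lemma}[{\cite[Lemma 2]{AAV}}]
\label{lem:detect}
Let $P_1,\dots,P_n$ be orthogonal projections, each commuting with all but $\Delta$ of the others, and let $Q$ be their product in any order. If $h=Qf$ satisfies $\sum_v\langle h,(I-P_v)h\rangle\ge\gamma\|h\|^2$, then $\|h\|^2\le\|f\|^2/(1+\gamma/\Delta^2)$.
\end{lemma}

\begin{lemma}[{\cite[Lemma 3.3]{BL}}]
\label{lem:BL}
Let $B$ be a real square matrix whose rows and columns have $\ell_1$ norm at most $L$. Suppose that $0<\epsilon\le L$ and $|\one_{S'}^{\mathsf T}B\one_S|\le\epsilon\sqrt{|S||S'|}$ for all sets $S,S'$. Then $\|B\|=O(\epsilon(1+\ln(L/\epsilon)))$.
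\end{lemma}

The lemma is stated in \cite{BL} for symmetric matrices. Our version follows by applying it to $\left(\begin{smallmatrix}0&B\\B^{\mathsf T}&0\end{smallmatrix}\right)$.

The third result is from \cite{CLV}. For fixed $\Delta$ and uniform activity $\lambda$, if $\|\Cor\|=O(1)$ under every boundary condition, then the mixing time is $O(n\log n)$.

Finally, by the max-flow min-cut theorem every $G\in\cG_d$ has a \emph{fractional orientation}. This is a family of weights $\theta_{uv}\ge0$ on ordered adjacent pairs such that
\begin{equation}
\label{eq:orient}
\theta_{uv}+\theta_{vu}=1,\qquad \sum_{v}\theta_{uv}\le d/2\quad\text{for every }u.
\end{equation}

\section{Approach to the Sharp Threshold}
\label{sec:approach}

We first describe informally what Theorem \ref{thm:bethe} predicts for $\cG_d$. When $\lambda$ is small, $\Lambda_v\approx\omega_v\exp(\sum_{u\sim v}\omega_u)$, and $H$ is close to the identity plus the matrix with entries $\sqrt{\omega_u\omega_v}$ on the edges. Orient the edges, and split $\sum_{u\sim v}\omega_u$ into an outgoing load $s^+$ and an incoming load $s^-$.

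Consider a graph built from layers of geometrically growing size, with edges directed towards the smaller layers and the same loads in each layer. The edge matrix has norm about $2\sqrt{s^+s^-}$, and $\lambda d/2=s^+\eee^{s^++s^-}$. The smallest value of this expression subject to $s^+s^-=1/4$ is attained at $s^+=\alpha$ and $s^-=1+\alpha$, where
\[
\alpha=\frac{\sqrt2-1}{2},\qquad \alpha(1+\alpha)=\frac14,\qquad \alpha\eee^{1+2\alpha}=\frac\kappa2 .
\]
Regular graphs correspond to $s^+=s^-=1/2$, which gives $\lambda d=\eee$.

The next lemma is what shows that no other structure is worse. Define
\[
F(z)=\tfrac12+2\alpha(z-\alpha)-(z-\alpha)^2 .
\]
On $[0,\kappa/2]$ this function is concave, $\frac13\le F\le\frac23$, and $|F'|\le1$.

\begin{lemma}
\label{lem:potential}
Let $q_v,s_v^-\ge0$ and $s_v^+\in[0,\kappa/2]$ satisfy $\sum_vq_v\eee^{s_v^++s_v^-}\le r\kappa/2$, where $r\le1$. Then
\[
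\sum_v\frac{q_vs_v^-}{1-F(s_v^+)}\le F\Big(\sum_vq_v\Big)-\frac{1-r}{3}.
\]
\end{lemma}

For the lower bound we need coexisting phases. A \emph{template} consists of a finite set $I$ of types, masses $m_i>0$, a symmetric nonnegative matrix $K=(k_{ij})$ with zero diagonal, and an orientation of the pairs with $k_{ij}>0$. Its \emph{load} is $\max_i\sum_{j:i\to j}k_{ij}m_j$. Its free energy is
\[
\Psi(x)=\sum_ix_i\Big(1+\ln\frac{m_i}{x_i}\Big)-\frac12x^{\mathsf T}Kx,\qquad x\in[0,\infty)^I .
\]
The maximum of $\Psi$ is attained. Every maximizer is positive and satisfies $x_i\eee^{(Kx)_i}=m_i$, so in particular $x_i\le m_i$.

\begin{lemma}
\label{lem:coexist}
For every $c>\kappa$ there is a template of load less than $c/2$ whose free energy has two distinct maximizers.
\end{lemma}

\subsection{Proofs.}

\begin{proof}[Proof of Lemma \ref{lem:potential}]
We first show that for $z\in(0,\kappa/2]$ and $z'\in[0,\kappa/2]$,
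\begin{equation}
\label{eq:twopoint}
z\Big(\ln\frac{\kappa}{2z}-z'\Big)\le F(z)\big(1-F(z')\big).
\end{equation}
Put $x=z-\alpha$, $y=z'-\alpha$ and $\psi=z\ln(z/\alpha)-x$. The left side equals $\frac14+\alpha(x-y)-xy-\psi$. So the right side minus the left side is
\[
\psi-\tfrac12x^2+\tfrac12y^2+xy\big(1-(2\alpha-x)(2\alpha-y)\big).
\]
We have $(1+u)\ln(1+u)-u\ge u^2/(2+\frac23\max\{u,0\})$ for $u>-1$. Taking $u=x/\alpha$ and using $x\le0.645$ gives $\psi\ge1.18x^2$. Both $2\alpha-x$ and $2\alpha-y$ lie in $[-0.231,0.622]$, so the coefficient of $xy$ is at most $1.144$ in absolute value. Since $0.68x^2+0.5y^2\ge1.16|xy|$, inequality \eqref{eq:twopoint} follows.

Now let $z_v=\frac\kappa2\eee^{-s_v^+-s_v^-}$ and $w_v=q_v/z_v$, so that $\sum_vw_v\le r$. By \eqref{eq:twopoint} with $z=z_v$ and $z'=s_v^+$, the sum in the lemma is at most $\sum_vw_vF(z_v)$. By concavity,
\[
\sum_vw_vF(z_v)+\Big(1-\sum_vw_v\Big)F(0)\le F\Big(\sum_vq_v\Big),
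\]
and $F(0)\ge1/3$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:coexist}]
Let $I=\{1,\dots,L\}$ and $b=(1+\alpha)/\alpha$. Put $k_{i,i+1}=k_{i+1,i}=\alpha b^{-i}$, oriented from $i+1$ to $i$, and let all other entries be zero. We keep $K$ fixed and vary the masses. For $x>0$ let $m(x)_i=x_i\eee^{(Kx)_i}$. Let $U$ be the open set of mass vectors of load less than $c/2$.

Take $x^\circ_i=(1+\xi)b^i$ with $\xi>0$. Then $(Kx^\circ)_i\le(1+\xi)(1+2\alpha)$, so the load of $m(x^\circ)$ is at most $(1+\xi)\alpha\eee^{(1+\xi)(1+2\alpha)}$. For small $\xi$ it follows that $m(tx^\circ)\in U$ for all $t\in(0,1]$.

Multiply $-\nabla^2\Psi(x^\circ)$ on both sides by $\mathrm{diag}(\sqrt{x^\circ_i})$. The result is tridiagonal, with diagonal entries $1$ and off-diagonal entries $(1+\xi)/2$. Its least eigenvalue $1-(1+\xi)\cos\frac{\pi}{L+1}$ is negative for large $L$. Hence $x^\circ$ is not a maximizer for any masses.

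Suppose that every $m\in U$ has a unique maximizer $x(m)$. This map is continuous, and it is injective because $m(x(m))=m$. By invariance of domain its image $X$ is open. So the set of $t\in(0,1]$ with $tx^\circ\in X$ is relatively open. It is also relatively closed, since $tx^\circ\in X$ means $x(m(tx^\circ))=tx^\circ$. It contains all small $t$, because for small masses $\Psi$ is strictly concave on the box $\prod_i[0,m_i]$, which contains all critical points. Thus $x^\circ\in X$, a contradiction.
\end{proof}

\section{The Bethe Criterion: Proof of Theorem \ref{thm:bethe}}
\label{sec:bethe}

The proof is a bootstrap. We show that \emph{any} positive lower bound on the gap makes the Bethe approximation accurate once the girth is large, both for the marginals and for the correlation matrix. Convexity then bounds $\|\Cor\|$ by a constant that does not depend on the gap we started from, and this in turn bounds the gap. The main step is the following.

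\begin{proposition}
\label{pro:accurate}
For all $\Delta,\lambda,\gamma>0$ and $\eta\in(0,1)$ there is a $g$ with the following property. Let $G$ have maximum degree at most $\Delta$ and girth at least $g$. Let $a\in[0,\lambda]^V$ satisfy $\gamma(a')\ge\gamma$ for all $0\le a'\le a$. Put $p_v=\mu(v\in\sigma)$ and $\omega_v=p_v/(1-p_v)$. Then, on the support of $a$,
\begin{enumerate}
\item[(i)] $\eee^{-\eta}a_v\le\Lambda_v(\omega)\le\eee^{\eta}a_v$ for every $v$;
\item[(ii)] $(1-\eta)\Cor^{-1}\preceq H(\omega)\preceq(1+\eta)\Cor^{-1}$.
\end{enumerate}
\end{proposition}

The difficulty in (ii) is that the error must be small in operator norm. Small entries and rapid decay of correlations do not suffice, as the averaging matrix on an expander shows. We obtain the operator bound by applying (i) to perturbed activities.

We also need two comparisons. The first is the field dynamics argument of \cite{CFYZ,CE}.

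\begin{lemma}
\label{lem:field}
Let $G$ have maximum degree at most $\Delta$ and let $a\in[0,\lambda]^V$. If $\|\Cor\|\le C_0$ for all activities $a'\le a$, then $\gamma(a)\ge\frac19(1+6\Delta\lambda)^{-C_0}$.
\end{lemma}

\begin{lemma}
\label{lem:vertex}
If $a'$ is obtained from $a\in[0,\lambda]^V$ by setting one activity to zero, then $1/\gamma(a)\le2+2(1+\lambda)/\gamma(a')$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:bethe}]
Each $\Lambda_v$ is increasing in $\omega$, and $\Lambda_v(t\omega)\le t\Lambda_v(\omega)$ for $t\le1$. Also $\rho_{uv}^2/(1-\rho_{uv}^2)\le\Lambda_v$. Hence
\begin{equation}
\label{eq:lip}
\|H(\omega)-H(t\omega)\|\le C_1(1-t)\qquad\text{for }\omega\in\cB(2\lambda),\ t\in[0,1],
\end{equation}
where $C_1$ depends only on $\Delta$ and $\lambda$.

\emph{Part \ref{bethe:fast}.} Let $\gamma_1$ be the bound of Lemma \ref{lem:field} for $C_0=4/\delta$, and let $1/\gamma_2=2+2(1+\lambda)/\gamma_1$. Choose $\eta\le\min\{1/2,\delta/(2C_1)\}$, and take $g$ from Proposition \ref{pro:accurate} for $\gamma_2$ and $\eta$. We prove by induction on the size of the support that $\|\Cor\|\le4/\delta$ for all $a\in[0,\lambda]^V$.

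Suppose this holds for supports of size less than $k$. By Lemma \ref{lem:field}, $\gamma(a)\ge\gamma_1$ for such supports. By Lemma \ref{lem:vertex}, $\gamma(a)\ge\gamma_2$ for supports of size at most $k$. So the proposition applies to every $a$ with support of size $k$. Part (i) gives $\eee^{-\eta}\omega\in\cB(\lambda)$, and \eqref{eq:lip} gives $H(\omega)\succeq(\delta/2)I$. Part (ii) then gives $\|\Cor\|\le4/\delta$, which completes the induction.

Lemma \ref{lem:field} and \eqref{eq:gap} now bound the relaxation time. The mixing time bound follows from \cite{CLV}.

\emph{Part \ref{bethe:slow}.} Suppose that $\Trel\le n/\delta$ for all $a\in[0,\lambda]^V$. Then $\gamma(a)\ge\delta$ by \eqref{eq:gap}. Choose $t_0\in(0,1)$ with $C_1(1-t_0)\le\delta/4$, and then $\eta\le1/4$ with $\eee^\eta t_0<1$. Take $g$ from the proposition for $\delta$ and $\eta$.

Fix $\omega\in\cB(\lambda)$. Outside the support of $\omega$ the matrix $H$ is the identity, so we restrict to this support. Let $\mathcal J$ be the set of $t\in(0,t_0]$ for which some activities in $(0,\lambda]$ have true odds $p_v/(1-p_v)=t\omega_v$ at every vertex.

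The map from activities to odds has Jacobian $I$ at zero, so $\mathcal J$ contains all small $t$. The set $\mathcal J$ is relatively closed by compactness, since odds never exceed activities. It is also relatively open. Indeed, for $t\in\mathcal J$, part (i) gives $a_v\le\eee^\eta\Lambda_v(t\omega)<\lambda$, and the Jacobian $\partial p/\partial\ln a=\Cov$ is invertible.

Thus $t_0\in\mathcal J$. By (ii) and \eqref{eq:cor}, $H(t_0\omega)\succeq\frac34\delta I$. By \eqref{eq:lip}, $H(\omega)\succeq\frac12\delta I$. Hence $\beta(G,\lambda)\ge\delta/2$.
\end{proof}

\subsection{Proofs.}

\begin{proof}[Proof of Proposition \ref{pro:accurate}]
We may assume $a>0$. Constants $C$ depend only on $\Delta,\lambda,\gamma$. Constants $C_T$ may also depend on an integer $T\ge1$.

\emph{Sweeps.} Color $G$ properly with $\Delta+1$ colors, and let $Q$ be the product of all the $P_v$, taken one color class at a time. Projections at non-adjacent vertices commute. By Lemma \ref{lem:detect} there is a $\zeta<1$, depending only on $\Delta,\lambda,\gamma$, such that $\|Qf\|\le\zeta\|f\|$ for all $f$ of mean zero. This holds at every $a'\le a$.

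We have $P_vf=f$ when $f$ does not depend on $\sigma_v$, and each color class enlarges the support of a function by at most one step. So only projections within distance $(\Delta+1)T$ of the support of $f$ act in $Q^Tf$. Since the projections are self-adjoint,
\begin{equation}
\label{eq:cone}
\Ex[hf]=\Ex[h\,Q^Tf]\quad\text{if the supports of $h$ and $f$ are more than $(\Delta+1)T$ apart.}
\end{equation}

\emph{Proof of (i).} Write $\mu_{-v}$ for the Gibbs distribution of $G-v$. For $u\sim v$ we have the exact identities
\[
\omega_v=a_v\,\mu_{-v}(\sigma\cap N(v)=\emptyset),\qquad
\mu_{-v}(u\notin\sigma)=\frac{1-p_u-p_v}{1-p_v}=\frac{1-\rho_{uv}^2}{1+\omega_u}.
\]
Therefore
\begin{equation}
\label{eq:eps}
\epsilon_v(a):=\ln\frac{\Lambda_v(\omega)}{a_v}=\ln\frac{\mu_{-v}(\sigma\cap N(v)=\emptyset)}{\prod_{u\sim v}\mu_{-v}(u\notin\sigma)} .
\end{equation}
In $G-v$ the neighbors of $v$ are pairwise at distance at least $g-2$. By \eqref{eq:cone} in $G-v$, the event that one neighbor is unoccupied has covariance at most $\zeta^{\lfloor(g-3)/(\Delta+1)\rfloor}$ with any event that depends only on the other neighbors. Each factor in the denominator of \eqref{eq:eps} is at least $1/(1+\lambda)$. Splitting off one neighbor at a time shows that $|\epsilon_v|\le\eta_g$, where $\eta_g\to0$ as $g\to\infty$. The same bound holds at every $a'\le a$.

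\emph{The error matrix.} Let $d_v$ be the degree of $v$. In terms of $p$,
\[
\ln\Lambda_v=\ln p_v+(d_v-1)\ln(1-p_v)-\sum_{u\sim v}\ln(1-p_u-p_v).
\]
Differentiating gives $\partial\ln\Lambda/\partial p=D^{-1/2}H(\omega)D^{-1/2}$, where $D=\mathrm{diag}(p_v(1-p_v))$. Also $\partial p/\partial\ln a=D^{1/2}\,\Cor\,D^{1/2}$. So $H(\omega)\Cor$ is similar to $I+M$, where $M_{vw}=\partial\epsilon_v/\partial\ln a_w$. It is also similar to the symmetric matrix $\Cor^{1/2}H(\omega)\Cor^{1/2}$. Hence (ii) holds if the spectral radius of $M$ is at most $\eta$.

Let $A=\mathrm{diag}(a)$. The spectral radius of $M$ is at most $\|A^{1/2}MA^{-1/2}\|\le\sqrt\lambda\,\|MA^{-1/2}\|$. We show that, for each fixed $T$ and all large $g$,
\begin{equation}
\label{eq:goal}
\|MA^{-1/2}\|\le CT\zeta^T .
\end{equation}
Taking $T$ large then proves (ii).

\emph{Truncation.} For $U\subseteq V$ let $e_U$ be the indicator of $\sigma\cap U=\emptyset$, and let $q_U=\Ex e_U\ge(1+\lambda)^{-|U|}$. By \eqref{eq:eps},
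\[
\epsilon_v=\ln q_{N[v]}-\sum_{u\sim v}\ln q_{\{u,v\}}+(d_v-1)\ln q_{\{v\}}.
\]
Thus $M_{vw}=\Ex[\phi_v\sigma_w]$, where
\[
\phi_v=\frac{e_{N[v]}}{q_{N[v]}}-\sum_{u\sim v}\frac{e_{\{u,v\}}}{q_{\{u,v\}}}+(d_v-1)\frac{e_{\{v\}}}{q_{\{v\}}}
\]
has mean zero, is bounded by $C$, and depends only on $N[v]$. Define
\[
B_{vw}=\Ex\big[\phi_v(\sigma_w-Q^T\sigma_w)\big],\qquad R=(\Delta+1)T+1 .
\]
By \eqref{eq:cone}, $B_{vw}=0$ when $v$ and $w$ are more than $R$ apart. Since $Q$ preserves means and positivity, $|B_{vw}|\le Cp_w\le Ca_w$.

Given vectors $x$ and $y$, put $f=\sum_wx_w\sigma_w/\sqrt{a_w}$ and $h=\sum_vy_v\phi_v$. Then $\cE(f)\le\|x\|^2$ and $\cE(h)\le C\|y\|^2$, so
\begin{equation}
\label{eq:tail}
\big|y^{\mathsf T}(M-B)A^{-1/2}x\big|=\big|\Cov(h,Q^Tf)\big|\le C\zeta^T\|x\|\,\|y\| .
\end{equation}
This remains true if $M$ and $B$ are computed at any $0<a'\le a$ while $A$ is kept fixed.

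The rows and columns of $BA^{-1/2}$ have $\ell_1$ norm at most $\eee^{CT}$. Choose $\lambda_0>0$, depending only on $\Delta,\lambda,\gamma,T$, so that the columns with $a_w<\lambda_0$ form a matrix of norm at most $\zeta^T$. This is possible because their entries are at most $C\sqrt{\lambda_0}$. Let $\hat B$ consist of the remaining columns, padded with zeros.

\emph{Testing on sets.} We bound $\one_{S'}^{\mathsf T}\hat B\one_S$. We may assume that $a_w\ge\lambda_0$ on $S$, and that each vertex of $S$ or $S'$ is within distance $R$ of the other set. Then $|S|$ and $|S'|$ agree up to a factor $C_T$.

For $t\ge0$ put $a^t_w=a_w\eee^{-t/\sqrt{a_w}}$ on $S$, and $a^t_w=a_w$ elsewhere. Let
\[
b(t)=\sum_{v\in S',\,w\in S}\frac{B_{vw}(a^t)}{\sqrt{a_w}},\qquad f=\sum_{w\in S}\frac{\sigma_w}{\sqrt{a_w}} .
\]
By \eqref{eq:tail}, the derivative of $\sum_{v\in S'}\epsilon_v(a^t)$ is within $C\zeta^T\sqrt{|S||S'|}$ of $-b(t)$. Integrating and using (i), for any $s>0$,
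\begin{equation}
\label{eq:average}
\Big|\frac1s\int_0^sb(t)\,dt\Big|\le C\zeta^T\sqrt{|S||S'|}+\frac{2\eta_g|S'|}{s}.
\end{equation}

We claim that $|b'(t)|\le C_T|S|$. The quantity $B_{vw}(a^t)$ depends on $t$ in three ways: through the at most $C_T$ projections acting on $\sigma_w$, through the numbers $q_U$ in $\phi_v$, and through the outer expectation. The first contributes at most $C_T$ to the derivative. The other two contribute $\Cov(\psi_{vw},f)$, where $\psi_{vw}$ is bounded by $C_T$ and depends only on spins within distance $2R$ of $v$.

At most $C_T|S|$ pairs $(v,w)$ contribute, and each spin affects at most $C_T$ of the functions $\psi_{vw}$. Hence $\cE(\sum_{v,w}\psi_{vw}/\sqrt{a_w})\le C_T|S|$. Also $\cE(f)\le|S|$. The claim follows from the Cauchy--Schwarz inequality and $\gamma(a^t)\ge\gamma$.

Combining the claim with \eqref{eq:average} at $s=\sqrt{\eta_g}$ gives
\[
|\one_{S'}^{\mathsf T}\hat B\one_S|=|b(0)|\le\big(C\zeta^T+C_T\sqrt{\eta_g}\big)\sqrt{|S||S'|}.
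\]
For large $g$ the second term in parentheses is at most $\zeta^T$. Lemma \ref{lem:BL} with $L=\eee^{CT}$ then gives $\|\hat B\|\le CT\zeta^T$. Together with \eqref{eq:tail} and the choice of $\lambda_0$, this proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:field}]
Sample $\sigma$, and reveal each of its elements at an independent exponential time of rate one. Let $S_t$ be the set revealed by time $t$. Given $S_t$, the set $\sigma\setminus S_t$ follows the hard-core model with activities $\eee^{-t}a$ on $G-N[S_t]$.

Write $\mu_t$ for this conditional law and $p_v$ for its marginals. Vertex $v$ is revealed at rate $p_v$, and the martingale $\Ex[f\mid S_t]$ then jumps by $\Cov_{\mu_t}(f,\sigma_v)/p_v$. So $V(t)=\Ex\Var(f\mid S_t)$ satisfies
\[
-V'(t)=\Ex\sum_v\frac{\Cov_{\mu_t}(f,\sigma_v)^2}{p_v}
\le\Ex\sum_v\frac{\Cov_{\mu_t}(f,\sigma_v)^2}{\Var_{\mu_t}\sigma_v}\le C_0V(t).
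\]
Hence $\Var f\le\eee^{C_0t}V(t)$.

Take $\eee^t=1+6\Delta\lambda$. The remaining activities are at most $1/(6\Delta)$, and $G\in\cG_\Delta$. Lemma \ref{lem:all} below, whose proof is independent of this section, gives
\[
V(t)\le9\,\Ex\sum_{v\in\sigma\setminus S_t}(f(\sigma)-f(\sigma-v))^2\le9\,\cE(f).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:vertex}]
Let $v$ be the vertex in question, and let $m=\Ex[f\mid v\notin\sigma]$. Then
\[
\Var f\le2\Ex\big(f(\sigma)-f(\sigma\setminus v)\big)^2+2\Ex\big(f(\sigma\setminus v)-m\big)^2 .
\]
The first expectation is at most $\cE(f)$. The second is at most
\[
(1+\lambda)\,\mu(v\notin\sigma)\Var(f\mid v\notin\sigma)\le(1+\lambda)\,\cE(f)/\gamma(a').\qedhere
\]
\end{proof}

\section{Slow Mixing and Hardness: Proof of Theorem \ref{thm:sparse}.\ref{sparse:above}}
\label{sec:lower}

As in \cite{Sly,SS}, we use a graph with two phases as a gadget for MAX-CUT. Because $\lambda$ is small, the whole analysis can be carried out on templates.

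Fix $c>\kappa$ and a template from Lemma \ref{lem:coexist}, and let $\Psi^*$ be the maximum of its free energy $\Psi$. Renumber the types so that two maximizers differ in coordinate $1$. Let $t-r$ and $t+r$ be the least and greatest values of $x_1$ over all maximizers, so that $r>0$.

For a graph $J$ with $h$ vertices and maximum degree at most $3$, define a larger template. Take one copy of the original for each $z\in V(J)$. For each edge $zz'$, join the two copies of type $1$ by a matrix entry $\eta>0$, oriented arbitrarily. Multiply the mass of type $1$ in copy $z$ by $\eee^{\eta t\deg z}$. For small $\eta$ the load is at most a constant $c'/2<c/2$, whatever $J$ is. The free energy of this template is
\begin{equation}
\label{eq:psiJ}
\Psi_J(x)=\sum_z\Psi(x^z)-\eta\sum_{zz'\in E(J)}(x_1^z-t)(x_1^{z'}-t)+\eta t^2|E(J)| .
\end{equation}

\begin{lemma}
\label{lem:cut}
For every $\xi>0$, all small enough $\eta$ and all $J$,
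\[
0\le\max\Psi_J-h\Psi^*-\eta(t^2-r^2)|E(J)|-2\eta r^2\,\mathrm{MAXCUT}(J)\le\xi\eta h .
\]
\end{lemma}

We realize $\Psi_J$ by a random graph. Let $I$ now denote its set of types, and let $N\ge|I|$. Type $i$ gets a class $V_i$ of $\lfloor m_iN/\lambda\rfloor$ vertices. Join each vertex of $V_i$ to each vertex of $V_j$ independently with probability $k_{ij}/N$, and orient the edges as in the template. Call this graph $G_0$.

Let $X$ be the set of vertices that have out-degree above $d/2$, have degree above $\Delta$, or lie on a cycle of length less than $6$. Here $\Delta$ is twice a uniform upper bound on the expected degrees, and $\Delta=\Theta(1/\lambda)$. Put $G=G_0-X$. Then $G\in\cG_d$, its girth is at least $6$, and its degrees are at most $\Delta$. The \emph{profile} of an independent set $\sigma$ is the vector $(|\sigma\cap V_i|/N)_{i\in I}$, and its \emph{weight} is $\lambda^{|\sigma|}$.

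\begin{lemma}
\label{lem:random}
Fix $\tau>0$. For all large $d$, and then all large $N$, the following hold uniformly in $J$.
\begin{enumerate}
\item[(i)] With probability at least $0.9$, for every $x$ the independent sets of $G$ with profile $x$ have total weight at most $\exp(N\Psi_J(x)+\tau N|I|)$.
\item[(ii)] Let the coordinates of $x$ lie in a fixed compact subset of $(0,\infty)$. With probability at least $0.9$, the independent sets of $G$ with profile within $\ell_1$ distance $\tau|I|$ of $x$ have total weight at least $\exp(N\Psi_J(x)-\tau N|I|)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:sparse}.\ref{sparse:above}]
For (a), let $J$ be a single edge and let $N\to\infty$, so that $n=\Theta(N)$. Let $S$, $S_0$ and $S'$ be the sets of configurations in which the first class of type $1$ contains more, equally many, and fewer occupied vertices than the second.

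By \eqref{eq:psiJ}, $\Psi_J\le2\Psi^*+\eta t^2$ on the profiles of $S_0$. At the two points $(x_1^z,x_1^{z'})=(t\pm r,t\mp r)$ formed from maximizers of $\Psi$, its value is larger than this by $\eta r^2$. For small $\tau$, Lemma \ref{lem:random} gives graphs with
\[
\mu(S_0)\le\eee^{-\Omega(N)}\min\{\mu(S),\mu(S')\}.
\]
Every transition out of $S$ enters $S_0$. Hence $\Phi_S\le2\mu(S_0)/\min\{\mu(S),\mu(S')\}=\eee^{-\Omega(n)}$.

For (b), there is an $\epsilon_0>0$ such that approximating $\mathrm{MAXCUT}(J)$ within $\epsilon_0h$ is NP-hard for graphs of maximum degree $3$ \cite{BK}. Choose $\xi$ small compared with $r^2\epsilon_0$, then $\eta$, and then $\tau$ small compared with $\eta r^2\epsilon_0h/|I|$. None of these depends on $J$. Take $N=|I|$ and $h$ large.

There are $\exp(O(|I|\ln N))$ profiles. The maximizers of $\Psi_J$ have coordinates in a fixed compact subset of $(0,\infty)$, by the equations they satisfy. So with probability at least $0.8$,
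\[
\big|N^{-1}\ln Z(G)-\max\Psi_J\big|\le2\tau|I| .
\]
By Lemma \ref{lem:cut}, a constant-factor approximation of $Z(G)$ then determines $\mathrm{MAXCUT}(J)$ within $\epsilon_0h$. The graph $G$ is sampled in polynomial time. The finitely many real constants may be replaced by close rational approximations, since this changes $\max\Psi_J$ by an arbitrarily small multiple of $h$. An FPRAS would thus give $NP\subseteq BPP$, and hence $NP=RP$.
\end{proof}

\subsection{Proofs.}

\begin{proof}[Proof of Lemma \ref{lem:cut}]
For the lower bound, take a maximum cut. Use a maximizer of $\Psi$ with $x_1=t+r$ on one side and a maximizer with $x_1=t-r$ on the other.

For the upper bound, let $x$ maximize $\Psi_J$. Its coordinates are at most the masses, so $|x_1^z-t|\le C$, where $C$ does not depend on $J$ or on $\eta\le1$. Let $y_z$ be the point of $[-r,r]$ nearest to $x_1^z-t$, and let $e_z\le C$ be its distance from $x_1^z-t$. Replacing $x_1^z-t$ by $y_z$ in the edge sum of \eqref{eq:psiJ} changes $\Psi_J$ by at most $3C\eta\sum_ze_z$.

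There is a $c_\xi>0$ such that $\Psi(x^z)\le\Psi^*-c_\xi$ whenever $e_z>\xi/(3C)$. If $3C^2\eta\le c_\xi$, it follows that $\Psi(x^z)+3C\eta e_z\le\Psi^*+\xi\eta$ for every $z$. Finally, $-\sum_{zz'}y_zy_{z'}$ is multilinear, so its maximum on $[-r,r]^h$ is $r^2(2\,\mathrm{MAXCUT}(J)-|E(J)|)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:random}]
In $G_0$, the expected total weight of independent sets with class sizes $n_i=x_iN$ is at most
\[
\prod_i\frac{(m_iN)^{n_i}}{n_i!}\,\exp\Big(-\sum_{i<j}k_{ij}n_in_j/N\Big)\le\eee^{N\Psi_J(x)} .
\]
Markov's inequality and a union bound over profiles prove (i).

In the proof of (ii), $o(1)$ denotes a quantity that can be made arbitrarily small by taking $d$ large and then $N$ large. Expected out-degrees are at most $(c'/c)(d/2)$. By Chernoff bounds and a count of short cycles, each vertex lies in $X$ with probability at most $\eee^{-\Omega(d)}+O_d(1/N)$. So with probability at least $0.95$ we have $\lambda|X|=o(1)N|I|$.

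Order the types, and put
\[
n_i=\lfloor x_iN\rfloor,\qquad b_i=\sum_{j<i}k_{ij}x_j,\qquad A_i=\lceil(1-\lambda)\eee^{-b_i}m_iN/\lambda\rceil .
\]
Build a random independent set of $G_0$ one class at a time. At step $i$, consider the vertices of $V_i$ with no neighbor chosen so far. Abort if there are fewer than $A_i$ of them, and otherwise choose $n_i$ of them uniformly.

The edges from $V_i$ to earlier classes have not been examined before step $i$. So the number of candidates is binomial, with success probability $\eee^{-b_i}-O(1/N)$, and the step aborts with probability $\eee^{-\Omega(N)}$. Since $|I|\le N$, with probability at least $0.95$ the graph $G_0$ is such that the procedure finishes with probability at least $3/4$.

Fix a $G_0$ with both properties. Each vertex is chosen with probability at most $n_i/A_i=O(\lambda)$. So with probability at least $1/2$ the procedure outputs a set that meets $X$ in $o(1)N|I|$ vertices. No single set is output with probability more than $\prod_i\binom{A_i}{n_i}^{-1}$. The total weight of such outputs is therefore at least
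\[
\frac12\prod_i\lambda^{n_i}\binom{A_i}{n_i}
=\exp\Big(N\sum_ix_i\Big(1+\ln\frac{m_i}{x_i}-b_i\Big)-o(1)N|I|\Big)
=\eee^{N\Psi_J(x)-o(1)N|I|}.
\]
Removing $X$ from these sets moves each profile by $o(1)|I|$, and it divides the total weight by at most $(1+\lambda)^{|X|}$. This proves (ii).
\end{proof}

\section{Upper Bounds on the Relaxation Time via Bochner's Identity}
\label{sec:upper}

Given $f$, put $g_u=\nabla_uf$ and $\cE=\cE(f)=\sum_ua_u\Ex[\chi_ug_u^2]$. Define
\[
\cD_u=\sum_{w\notin N[u]}a_w\Ex\big[\chi_u\chi_w(\nabla_wg_u)^2\big],\qquad \cD=\sum_ua_u\cD_u,
\]
\[
\cT=2\sum_{uv\in E}a_ua_v\Ex\big[\chi_u\chi_v|g_ug_v|\big].
\]
Our starting point is the Bochner identity of \cite{BCDP,KKO}, which was applied to the hard-core model in \cite{GJMPPS}.

\begin{lemma}
\label{lem:bochner}
If $\cT\le(1-\gamma)\cE+\cD$ for all $f$, then $\gamma(a)\ge\gamma$.
\end{lemma}

The eigenvalue criterion of \cite{CCCYZ} comes from discarding the second-order term $\cD$. Keeping this term is what removes the maximum degree. A free vertex with many free neighbors is blocked quickly. So a function cannot concentrate on configurations with such a vertex unless it has a large gradient, and $\cD$ pays for exactly this gradient. Chen and Liu \cite{CL} use a Bochner identity localized on stars for other spin systems on graphs of girth five.

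\begin{lemma}
\label{lem:all}
If $d\ge1$, $G\in\cG_d$ and $\lambda\le1/(6d)$, then $\gamma(a)\ge7/60$ for all $a\in[0,\lambda]^V$.
\end{lemma}

\begin{lemma}
\label{lem:girth}
For every $r<1$ there is a $\lambda_1\in(0,1/4]$ such that the following holds. If $G\in\cG_d$ has girth at least $6$ and $\lambda\le\min\{\lambda_1,r\kappa/d\}$, then $\gamma(a)\ge(1-r)/4$ for all $a\in[0,\lambda]^V$.
\end{lemma}

By \eqref{eq:gap}, these two lemmas give Parts \ref{sparse:all} and \ref{sparse:below} of Theorem \ref{thm:sparse}. The proof of Lemma \ref{lem:girth} uses the following estimate, which is uniform in the number of vertices.

\begin{lemma}
\label{lem:block}
Consider the hard-core model on a graph with no edges. Let $Y$ be the indicator of $\sigma=\emptyset$, and write $\pi=\Ex Y=\eee^{-s}$. Then every $g$ satisfies $\Var g\le\cE(g)$ and
\[
(1+s)\,\Ex[(Y-\pi)g^2]\le5\sqrt{\Ex[g^2]\,\cE(g)}+5\,\cE(g).
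\]
\end{lemma}

\subsection{Proofs.}

\begin{proof}[Proof of Lemma \ref{lem:bochner}]
The form $\cE$ is the Dirichlet form of the generator
\[
Lf(\sigma)=\sum_wa_w\chi_w\nabla_wf(\sigma)-\sum_{w\in\sigma}\nabla_wf(\sigma-w).
\]
Let $L_u$ be the corresponding generator on $G-N[u]$. When $u$ is free, subtracting $Lf(\sigma+u)$ from $Lf(\sigma)$ gives
\[
\nabla_u(-Lf)=g_u-L_ug_u+\sum_{w\in N[u]}a_w\chi_wg_w .
\]
Multiply by $a_u\chi_ug_u$, take expectations and sum over $u$. Conditioned on $u$ being free, $\mu$ is the Gibbs distribution of $G-N[u]$, so the term with $L_u$ contributes $\cD$. The terms with $w=u$ are nonnegative. Thus $\Ex(Lf)^2\ge\cE+\cD-\cT\ge\gamma\cE$. For an eigenfunction of $-L$ with eigenvalue $\gamma(a)$, the left side equals $\gamma(a)\cE$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:all}]
Take $\theta$ as in \eqref{eq:orient}, so that $\sum_v\theta_{uv}a_v\le1/12$ for every $u$. Put $S_v=\sum_u\theta_{uv}a_u\chi_u|g_u|$. Then
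\[
\cT=2\sum_va_v\Ex[\chi_v|g_v|S_v]\le\tfrac12\cE+2\sum_va_v\Ex[\chi_vS_v^2].
\]
Expand $S_v^2$ as a sum over ordered pairs $(u,w)$, and sum over $v$ first. In $\sum_va_v\Ex[\chi_vS_v^2]$, the pairs with $u=w$ contribute at most $\lambda\cE/12$. The adjacent pairs contribute at most $\cT/12$. By $2|g_ug_w|\le g_u^2+g_w^2$, the remaining pairs contribute at most
\[
\sum_ua_u\sum_v\theta_{uv}a_v\sum_{w\in N(v)\setminus N[u]}a_w\Ex[\chi_u\chi_v\chi_wg_u^2].
\]

In the innermost sum use $g_u(\sigma)^2\le\frac54g_u(\sigma+w)^2+5(\nabla_wg_u)^2$. Recall that $a_w\mu(\sigma)=\mu(\sigma+w)$. In the configuration $\sigma+w$ the vertex $u$ is free, and $w$ is the only occupied neighbor of $v$. So each configuration arises from at most one $w$, and the innermost sum is at most $\frac54\Ex[\chi_ug_u^2]+5\cD_u$. Since $\lambda\le1/6$, we obtain
\[
\cT\le\tfrac12\cE+\tfrac16\big(\tfrac16\cE+\cT+\tfrac54\cE+5\cD\big).
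\]
This rearranges to $\cT\le\frac{53}{60}\cE+\cD$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:block}]
The first inequality is tensorization of variance. Write $g=\Ex g+\tilde g$. Then $\pi\tilde g(\emptyset)^2\le\Var g\le\cE(g)$. Moreover $s\le\sum_wa_w$ and $\tilde g(\emptyset)^2\le2\tilde g(\{w\})^2+2(\nabla_wg(\emptyset))^2$, so
\[
s\pi\tilde g(\emptyset)^2\le2\Var g+2\cE(g)\le4\cE(g).
\]
Hence $(1+s)\pi\tilde g(\emptyset)^2\le5\cE(g)$. Finally,
\[
\Ex[(Y-\pi)g^2]\le\pi\big(g(\emptyset)^2-(\Ex g)^2\big)=2\pi\,\Ex g\cdot\tilde g(\emptyset)+\pi\tilde g(\emptyset)^2 ,
\]
and the lemma follows from $(1+s)\pi\le1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:girth}]
Let $\ell_v=\ln(1+a_v)$, so that $\ell_v\le a_v\le(1+\lambda)\ell_v$. Take $\theta$ as in \eqref{eq:orient}, and define the random loads
\[
s_v^+=\sum_w\theta_{vw}\ell_w\chi_w\in[0,\kappa/2],\qquad s_v^-=\sum_w\theta_{wv}\ell_w\chi_w,\qquad \tau_v=\frac{s_v^-}{1-F(s_v^+)} .
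\]
Write $\cT$ as a sum over ordered pairs $(u,v)$ with weights $\theta_{uv}$. In each nonzero term $\tau_v>0$, and we use $2|g_ug_v|\le g_v^2/\tau_v+\tau_vg_u^2$. This gives
\begin{equation}
\label{eq:schur}
\cT\le(1+\lambda)\sum_ua_u\Ex[\chi_uW_ug_u^2],\qquad W_u=1-F(s_u^+)+\sum_v\theta_{uv}\ell_v\chi_v\tau_v .
\end{equation}

Fix $u$. Condition on $u$ being free, and on all spins except those at distance exactly $2$ from $u$. Until further notice, expectations are conditional. Since the girth is at least $6$, the vertices at distance $2$ are pairwise non-adjacent, and each has exactly one neighbor in $N(u)$. Also $N(u)$ is an independent set. For $v\in N(u)$ let $A_v$ be the set of vertices in $N(v)\setminus\{u\}$ that have no occupied neighbor. The blocks $A_v$ are disjoint, and their spins are independent.

The vertex $v$ is free exactly when $A_v$ is unoccupied, and its free neighbors are then $A_v\cup\{u\}$. So on the event $\chi_v=1$, the quantities $s_v^\pm$ and $\tau_v$ take fixed values $\bar s_v^\pm$ and $\bar\tau_v$. With $s_v=\sum_{w\in A_v}\ell_w$,
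\[
\pi_v:=\Ex\chi_v=\eee^{-s_v},\qquad \bar s_v^++\bar s_v^-=s_v+\ell_u,\qquad \bar\tau_v\le3(1+s_v).
\]

Put $c_v=\theta_{uv}\ell_v$. Then $\sum_vc_v\le r\kappa/2<1$, $c_v\le\lambda$ and $\sum_vc_v^2\le\lambda$. Apply Lemma \ref{lem:potential} with $q_v=c_v\pi_v$ and with $r'=(1+\lambda)r<1$ in place of $r$. Since $\sum_vq_v=\Ex s_u^+$ and $|F'|\le1$, we get
\begin{equation}
\label{eq:W}
W_u\le1-\frac{1-r'}{3}+|s_u^+-\Ex s_u^+|+\sum_vc_v\bar\tau_v(\chi_v-\pi_v).
\end{equation}

It remains to bound the two fluctuation terms. Write $g=g_u$, and let
\[
m=\Ex g^2,\qquad D_v=\sum_{w\in A_v}a_w\Ex[\chi_w(\nabla_wg)^2],\qquad D=\sum_vD_v.
\]
Apply Lemma \ref{lem:block} in each block, given the other blocks, and then use Cauchy--Schwarz:
\[
\sum_vc_v\bar\tau_v\Ex[(\chi_v-\pi_v)g^2]\le15\sum_vc_v\big(\sqrt{mD_v}+D_v\big)\le15\sqrt{\lambda mD}+15\lambda D .
\]

Next let $f_0=|s_u^+-\Ex s_u^+|$. Since $s_u^+=\sum_vc_v\chi_v$, we have $\Ex f_0\le\sqrt\lambda/2$. Expose the blocks one at a time, and expand $\Cov(f_0,g^2)$ in martingale differences. The difference of $f_0$ at block $v$ is at most $c_v$ in absolute value. That of $g^2$ has $L^1$ norm at most $\Ex|g^2-\hat g^2|$, where $\hat g$ is $g$ with block $v$ resampled. Now $\Ex(g-\hat g)^2\le2D_v$ and $\Ex(g+\hat g)^2\le4m$. Therefore
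\[
\Ex[f_0g^2]\le\tfrac12\sqrt\lambda\,m+\sum_vc_v\sqrt{8mD_v}\le\tfrac12\sqrt\lambda\,m+3\sqrt{\lambda mD}.
\]

Insert these two bounds into \eqref{eq:W} and use $2\sqrt{mD}\le m+D$:
\[
\Ex[W_ug^2]\le\Big(1-\frac{1-r'}{3}+10\sqrt\lambda\Big)m+(9\sqrt\lambda+15\lambda)D .
\]
Now remove the conditioning. On the event that $u$ is free, $m$ averages to $\Ex[\chi_ug_u^2]$ and $D$ averages to at most $\cD_u$. If $\lambda_1$ is small enough in terms of $r$, then \eqref{eq:schur} gives $\cT\le(1-\frac{1-r}{4})\cE+\cD$. Lemma \ref{lem:bochner} completes the proof.
\end{proof}

\end{document}
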